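\documentclass[10pt,a4paper,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\diag}{diag}
\let\phi=\varphi
\let\e=\varepsilon

\newtheorem*{theo}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{exmp}[theorem]{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Closed and periodic geodesics in Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\ge 4$ we construct a closed Lorentzian manifold in which no geodesic closes up, not even as an unparameterized curve. On the other hand, every closed Lorentzian manifold contains a geodesic of bounded velocity. For surfaces we determine the least number of closed geodesics in terms of the winding of the light cones.
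\end{abstract}
\maketitle

\section{Introduction}

Every closed Riemannian manifold contains a closed geodesic. For indefinite metrics the corresponding question has two versions, since a lightlike geodesic can return to its initial direction with a different speed. Following Suhr \cite{Su}, call a nonconstant geodesic $\gamma$ {\it periodic} if $\gamma(T)=\gamma(0)$ and $\dot\gamma(T)=c\,\dot\gamma(0)$ for some $T>0$ and $c\in\R$, and call it {\it closed} if this holds with $c=1$. Periodic geodesics that are not closed are lightlike and incomplete. In \cite{ABZ} they are called weakly closed.

Galloway \cite{Ga} found a periodic geodesic on every closed Lorentzian surface, and Suhr \cite{Su} improved this to two closed geodesics. Burns and Matveev \cite[Question 9.1.1]{BM} asked what happens in higher dimensions. Allout, Belkacem and Zeghib \cite{ABZ} constructed closed Lorentzian $3$-manifolds without closed geodesics, but each of them has infinitely many periodic ones. The examples without periodic geodesics in \cite{ABZ} and \cite{AC} have signature $(2,4)$. To our knowledge it has remained open whether every closed Lorentzian manifold contains a periodic geodesic.

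We answer this in the negative, and we complement the answer by two existence results. Call a nonconstant maximal geodesic {\it bounded} if its velocity stays in a compact subset of $TM$. Closed geodesics are bounded, and bounded geodesics are complete. The {\it winding number} of a Lorentzian surface counts the half turns of its light cones (definition \ref{D1}).

\begin{theo}\leavevmode
\begin{enumerate}
\item For every $n\ge4$ there is a closed, orientable and time orientable Lorentzian $n$-manifold without periodic geodesics. For $n\ge 5$ there are locally homogeneous examples, and these exist in every indefinite signature.
\item Every closed Lorentzian manifold contains a bounded geodesic that is spacelike or lightlike.
\item A Lorentzian metric of winding number $m\ge1$ has at least $2m$ definite closed geodesics on the torus, and at least $m+1$ on the Klein bottle. For every $m$ there are metrics with exactly this many closed geodesics.
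\end{enumerate}
\end{theo}

For $m=0$ the least numbers are $4$ and $2$ by \cite{Su}, where the torus with even $m$ is treated as well. Part (3) thus completes Suhr's count.

Two questions are not settled here. We do not know whether part (1) holds for $n=3$. Moreover our examples are incomplete, so they do not decide whether a complete closed Lorentzian manifold must contain a closed geodesic \cite[Problem 1.2]{AC}.

Section \ref{S2} reviews the earlier results and the ideas we take from them. Section \ref{S3} provides the tools. The three parts of the theorem are proved in section \ref{S4}.

\subsection*{Notation}
Manifolds are connected and of dimension at least two, and metrics are $C^\infty$. A geodesic is {\it definite} if it is timelike or spacelike. Geodesics with the same image are counted once. We describe a metric $g$ by its Hamiltonian $H=\frac12g^{-1}$ on $T^*M$. A dot denotes the derivative along a geodesic, and a prime the derivative with respect to the coordinate $x$.

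\section{Historical remarks on existence and nonexistence}\label{S2}

The starting point is the following result for surfaces.

\begin{theorem}[\cite{Su}]
A closed Lorentzian surface has at least two closed geodesics, and at least one definite closed geodesic. If it is orientable and time orientable, it has at least four closed geodesics.
\end{theorem}

The numbers two and four are attained by a Klein bottle of winding number zero, which goes back to \cite{Ga}, and by its orientation cover. We will use the main step of Suhr's proof (lemma 4.13 in the arXiv version).

\begin{lemma}[\cite{Su}]\label{Lann}
If a compact annulus in a Lorentzian surface has lightlike boundary and contains a timelike or a spacelike loop, then it contains a definite closed geodesic.
\end{lemma}

In higher dimensions the known counterexamples are compact quotients of Lie groups with left invariant metrics.

\begin{theorem}[\cite{ABZ}]
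The groups $\mathrm{SL}(2,\R)$ and $\mathrm{Sol}$ carry left invariant Lorentzian metrics whose compact quotients have no closed geodesics, but countably many periodic ones. There is a closed manifold of signature $(2,4)$ without periodic geodesics.
\end{theorem}

\begin{theorem}[\cite{AC}]
There is a geodesically complete closed manifold of signature $(2,4)$ without closed geodesics.
\end{theorem}

Our constructions start from the example on $\mathrm{Sol}$, so we recall it.

\begin{exmp}[\cite{ABZ}]\label{Esol}
The metric $2e^tdt\,dy_1+e^{-2t}dy_2^2$ descends to the mapping torus of a hyperbolic automorphism of $T^2$ with positive eigenvalues and eigencoordinates $y_1,y_2$. Let $\tau,p_1,p_2$ be the momenta of $t,y_1,y_2$, and put $q_1=e^{-t}p_1$, $q_2=e^tp_2$. Then
$$H=\tau q_1+\tfrac12q_2^2,\qquad \dot q_1=-q_1^2,\qquad \dot\tau=\tau q_1-q_2^2 .$$
A closed geodesic would therefore have $q_1=q_2=0$. It would run along a $y_1$-line, and these lines have irrational slope in the fibers. So no geodesic is closed. The $t$-lines, however, are lightlike pregeodesics. They form the suspension flow, which has infinitely many periodic orbits.
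\end{exmp}

We borrow both mechanisms of this example, the monotone momentum and the irrational eigenlines. For $n\ge5$ we replace the base circle by a $2$-torus, over which the lightlike flow can move in an irrational direction. The bundles are built from units of number fields, as in the construction of Oeljeklaus and Toma \cite{OT}.

For $n=4$ there are not enough units, and one direction in the base has trivial monodromy. We block this direction by lightlike hypersurfaces that a geodesic can cross in one sense only, like the lightlike circles of the Clifton--Pohl torus. The main task is to do so without creating periodic geodesics between these hypersurfaces. The fiber part $\frac12q_2^2+q_1q_2$ of our Hamiltonian is that of the complete metric on $\mathrm{Sol}$ used in \cite{AC}.

\section{Generalities about torus bundles and surfaces}\label{S3}

\subsection{Geodesics in torus bundles}\label{S31}
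Let $\Gamma_0\subset\R^2$ be a lattice, let $\alpha_1,\dots,\alpha_d$ be linear forms on $\R^2$, and put $D(z)=\diag(e^{\alpha_1(z)},\dots,e^{\alpha_d(z)})$. Let $\Lambda\subset\R^d$ be a lattice that meets the coordinate axes only in $0$ and satisfies $D(z_0)\Lambda=\Lambda$ for all $z_0\in\Gamma_0$. The quotient $M$ of $\R^2\times\R^d$ by the maps
$$(z,y)\mapsto(z+z_0,\,D(z_0)y+y_0),\qquad z_0\in\Gamma_0,\ y_0\in\Lambda,$$
is a $T^d$-bundle over $T^2$. The coordinate fields of $\R^2$ and the fields $e^{\alpha_i(z)}\partial_{y_i}$ descend to a global frame of $M$.

Let $P\in(\R^2)^*$ and $p_i$ be the momenta of $z$ and $y_i$, and put $q_i=e^{\alpha_i(z)}p_i$. Then $P$ and $q$ are well defined on $T^*M$. Consider a smooth function $H(z,P,q)$ which is $\Gamma_0$-periodic in $z$ and a nondegenerate quadratic form in $(P,q)$. It defines a metric on $M$. The $p_i$ are first integrals of the geodesic flow of the universal cover, and Hamilton's equations read
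\begin{equation}\label{ham}
\dot z=\frac{\partial H}{\partial P},\quad
\dot y_i=e^{\alpha_i(z)}\frac{\partial H}{\partial q_i},\quad
\dot P=-\frac{\partial H}{\partial z}-\sum_iq_i\frac{\partial H}{\partial q_i}\,\alpha_i,\quad
\dot q_i=\alpha_i(\dot z)\,q_i .
\end{equation}
If $H$ does not depend on $z$, the metric comes from a left invariant metric on $\R^2\ltimes_D\R^d$ and is locally homogeneous.

A periodic geodesic of $M$ gives a solution of \eqref{ham} with
\begin{equation}\label{per}
z(T)=z(0)+z_0,\qquad (P,q)(T)=c\,(P,q)(0)
\end{equation}
for some $z_0\in\Gamma_0$.

\begin{lemma}\label{L1}
For a periodic geodesic we have $c>0$, and the following holds.
\begin{enumerate}[(a)]
\item Each $q_i$ vanishes identically or nowhere. In the second case $c=e^{\alpha_i(z_0)}$.
\item If $H\neq0$, then $c=1$.
\item It is impossible that $z$ and all but one of the $y_i$ are constant.
\end{enumerate}
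\end{lemma}

\begin{proof}
We have $c\ne0$ and $\gamma(T+s)=\gamma(cs)$. If $c<0$, differentiation at $s=T/(c-1)$ would give a zero of $\dot\gamma$. Claim (a) follows from $q_i=e^{\alpha_i(z)}p_i$, and (b) from $H=c^2H$. In the situation of (c) we have $z_0=0$, so $y(T)-y(0)\in\Lambda$. This vector lies on a coordinate axis, and it is nonzero because $\dot\gamma$ never vanishes. That contradicts the choice of $\Lambda$.
\end{proof}

The identity $\gamma(T+s)=\gamma(cs)$ also shows that the extrema over $[0,T]$ of a smooth function on $M$ are local extrema along $\gamma$, even if they occur at $0$ or $T$. We will further use the following observation.

\begin{lemma}\label{L2}
Let $f\in C^1([0,T])$ with $f(0)=f(T)$, and let $w\in\R$. If $\dot f>0$ on $f^{-1}(w)$, or if $\dot f<0$ on $f^{-1}(w)$, then $f^{-1}(w)$ is empty.
\end{lemma}

\begin{proof}
The zeros of $f-w$ are simple, and consecutive simple zeros have derivatives of opposite signs. So there is at most one zero. A single simple zero is incompatible with $f(0)=f(T)$.
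\end{proof}

\subsection{The winding number of a surface}\label{S32}
A line field on $T^2=\R^2/\Z^2$ is a map to $\R P^1$. It induces a homomorphism $\rho\colon H_1(T^2,\Z)\to H_1(\R P^1,\Z)=\Z$. A Lorentzian torus has two lightlike foliations $\mathfrak F^\pm$, where $\mathfrak F^+$ is the one met first when a timelike line is turned in the positive sense. Both are homotopic to every timelike line field, so all of these have the same $\rho$.

\begin{definition}\label{D1}
The {\it winding number} of a Lorentzian torus is the integer $m\ge0$ for which the image of $\rho$ is $m\Z$. The winding number of a Lorentzian Klein bottle is that of its orientation cover.
\end{definition}

We recall the classical description of a smooth foliation of $T^2$ (see \cite[Chapter I, \S4]{HH}). Its closed leaves are noncontractible, and their union is closed. If there is no closed leaf, then $\rho=0$. Otherwise $\rho$ vanishes on the class of the closed leaves, and its value on a complementary generator is a sum of terms $\pm1$, one for each Reeb component. In particular each of $\mathfrak F^\pm$ has at least $m$ Reeb components.

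\section{The least number of closed and periodic geodesics}\label{S4}

The theorem of the introduction consists of the following four statements.

\begin{theorem}\label{T5}
Let $k,l\ge1$ and $k+l\ge5$. Some torus bundle over $T^2$ carries a locally homogeneous metric of signature $(k,l)$ without periodic geodesics.
\end{theorem}

\begin{theorem}\label{T4}
Let $N$ be the mapping torus of $A\in\mathrm{SL}(2,\Z)$, where $\operatorname{tr}A>2$. Then $N\times S^1$ carries a time orientable Lorentzian metric without periodic geodesics.
\end{theorem}

\begin{theorem}\label{Tb}
Every closed Lorentzian manifold contains a bounded geodesic that is spacelike or lightlike.
\end{theorem}

\begin{theorem}\label{T2}
Let $m\ge1$. A Lorentzian torus of winding number $m$ contains $2m$ definite closed geodesics, and a Lorentzian Klein bottle of winding number $m$ contains $m+1$. In both cases there is a metric with no further closed geodesic.
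\end{theorem}

\subsection{Dimension five and higher}

\begin{proof}[Proof of theorem \ref{T5}]
Put $d=k+l-2\ge3$ and fix signs $\e_2,\dots,\e_d\in\{\pm1\}$.

Choose a totally real number field $F$ of degree $d$ whose only proper subfield is $\Q$. For instance, let $X^d+h(X)\in\Z[X]$, $\deg h<d$, be a polynomial whose reductions modulo finitely many primes force the Galois group $S_d$. If $R$ is a large multiple of these primes, then $\prod_{j=1}^d(X-jR)+h(X)$ has the same reductions and $d$ real roots. Any of its roots generates such a field.

Let $\sigma_1,\dots,\sigma_d$ be the embeddings of $F$, and let $\Lambda\subset\R^d$ be the image of the ring of integers. This lattice meets the axes only in $0$. By Dirichlet's theorem, $\eta\mapsto(\log\sigma_i(\eta))_{i\ge2}$ maps the totally positive units isomorphically onto a lattice in $\R^{d-1}$. Hence there are multiplicatively independent totally positive units $\eta_1,\eta_2$ with $\e_i\log\sigma_i(\eta_1)>0$ for all $i\ge2$. Put
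$$\Gamma_0=\Z^2,\qquad \alpha_i(z)=z_1\log\sigma_i(\eta_1)+z_2\log\sigma_i(\eta_2).$$
For $z\in\Z^2$ the map $D(z)$ is multiplication by the unit $\eta_1^{z_1}\eta_2^{z_2}$, so section \ref{S31} applies. If $z\ne0$, this unit is irrational and therefore generates $F$. Consequently
\begin{equation}\label{dist}
\alpha_1(z),\dots,\alpha_d(z)\ \text{ are nonzero and pairwise distinct for }z\in\Z^2\setminus\{0\}.
\end{equation}

Let $U$ span $\ker\alpha_1$. By \eqref{dist} we have $\R U\cap\Z^2=\{0\}$. Choose $W\in\R^2$ with $\alpha_1(W)=1$ and $\R W\cap\Z^2=\{0\}$, and define
\begin{equation}\label{H5}
H=\tfrac12P(W)^2+P(U)\,q_1+\tfrac12\sum_{i\ge2}\e_iq_i^2 .
\end{equation}
Up to replacing $H$ by $-H$, the choices of signs give all indefinite signatures. If all $\e_i=1$, the metric is Lorentzian. It is then time orientable, since it has constant coefficients in a global frame. By \eqref{ham},
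$$\dot z=P(W)\,W+q_1U,\qquad \dot P=-P(U)\,q_1\,\alpha_1-\sum_{i\ge2}\e_iq_i^2\,\alpha_i .$$
Assume that there is a periodic geodesic.

Suppose first that $q_1\ne0$. The $U$-component of $z_0$ is $\int_0^Tq_1\ne0$, so $z_0\neq 0$. Lemma \ref{L1}(a) and \eqref{dist} give $c\ne1$ and $q_i=0$ for $i\ge2$. Since $\alpha_1(U)=0$, the function $P(U)$ is constant, and it vanishes because $c\neq1$. Then $P$ is constant, and it vanishes for the same reason. So $\dot z=q_1U$ and $z_0\in\R U$, a contradiction.

Suppose now that $q_1=0$. Then $z_0\in\R W$, so $z_0=0$. If some $q_i\ne0$, then $c=1$, while the value of $P$ on the vector $(1,0)$ strictly decreases by the choice of $\eta_1$. This contradicts \eqref{per}. Hence $q=0$, and $P$ and $\dot z$ are constant. As $z_0=0$, we get $\dot z=0$. Moreover $\dot y_i=0$ for $i\ge2$, which contradicts lemma \ref{L1}(c).
\end{proof}

\subsection{Dimension four}

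The metric will depend on three functions $\theta,\nu,a$ on a circle. Only the first requires some care.

\begin{lemma}\label{L3}
There are a circle $\R/L\Z$, divided into two closed arcs $I$ and $J$ with common endpoints, and a smooth map $\theta\colon\R/L\Z\to\R/2\pi\Z$ with the following properties: $\theta=0$ on $J$, $\theta(x_*)=\pi$ for some $x_*\in I$, and
\begin{equation}\label{theta}
|\theta'|\ne|\cos\theta|\quad\text{wherever }\sin\theta\ne0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi(x)=xe^{x/(1+x)}$ for $x>-1$, and $\phi(x)=0$ for $x\le-1$. This function is smooth. With $s=-x/(1+x)$ we have $\phi'=e^{-s}(1-s-s^2)$. Thus $-5e^{-2}\le\phi'<1$ for $x<0$, and $\phi'>1$ for $x>0$.

For $x\le1$ put $\theta=\arctan\sinh\phi$, so that $\theta'=\phi'\cos\theta$. Here $|\theta'|=|\cos\theta|$ holds only at $x=0$, where $\theta=0$. On $(0,1]$ we can write $\theta'=v(\theta)$ with $v>\cos$. Extend $v$ to a smooth function on $(0,\pi]$ with $v>|\cos|$ and $v=2$ near $\pi$. Continue $\theta$ as a solution of $\theta'=v(\theta)$ until it reaches $\pi$ at a point $x_*$.

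For $x\ge x_*$ put $\theta(x)=2\pi-\theta(2x_*-x)$. The result is smooth and satisfies \eqref{theta}. Take $I=[-1,2x_*+1]$, $J=[2x_*+1,2x_*+2]$ and $L=2x_*+3$.
\end{proof}

Choose smooth functions $\nu$ and $a$ on $\R/L\Z$ such that
\begin{gather*}
\nu=0\text{ on }I,\qquad \nu>0\text{ in the interior of }J,\qquad \nu'<1,\\
a>0,\qquad a'>0\text{ on }I .
\end{gather*}
Let $e^{-\ell},e^{\ell}$ be the eigenvalues of $A$. In section \ref{S31} take $d=2$, $z=(t,x)$, $\alpha_1=-t$, $\alpha_2=t$ and $\Gamma_0=\ell\Z\times L\Z$, and let $\Lambda$ be $\Z^2$ written in an eigenbasis of $A$. The eigenlines of $A$ are irrational, so $\Lambda$ is admissible, and $M=N\times S^1$. Write $P=(\tau,\xi)$ and $Z=\tau+\nu\xi$. Define
\begin{equation}\label{H4}
H=aK+\tfrac12q_2^2+q_1q_2,\qquad K=\tfrac12Z^2+\tfrac12\xi^2\sin^2\theta+\xi q_1\cos\theta .
\end{equation}

\begin{proof}[Proof of theorem \ref{T4}]
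We have
$$2H=aZ^2+(q_1+q_2)^2+\big(a\xi^2\sin^2\theta+2a\xi q_1\cos\theta-q_1^2\big).$$
The last bracket is a form in $(\xi,q_1)$ of determinant $-a\sin^2\theta-a^2\cos^2\theta<0$. So the metric is Lorentzian. It is time orientable, since the $1$-form with $P=0$ and $q=(1,-1)$ is timelike. The equations \eqref{ham} give
\begin{align*}
\dot t&=aZ, & \dot x&=a(\nu Z+\xi\sin^2\theta+q_1\cos\theta),\\
\dot\tau&=a\xi q_1\cos\theta-q_2^2, & \dot\xi&=-a'K-a\xi\big(\nu'Z+\theta'\sin\theta\,(\xi\cos\theta-q_1)\big),\\
\dot q_1&=-aZq_1, & \dot q_2&=aZq_2,\\
\dot y_1&=e^{-t}(a\xi\cos\theta+q_2), & \dot y_2&=e^t(q_1+q_2).
\end{align*}
Call a point of $I$ a {\it wall} if $\sin\theta=0$ there. At a wall we have
\begin{equation}\label{wall}
\dot x=aq_1\cos\theta=\pm aq_1 .
\end{equation}
The endpoints of $I$ are walls with the sign $+$, and $x_*$ is a wall with the sign $-$.

Assume that there is a periodic geodesic. We regard $x$ as a real valued function along it and write $z_0=(t_0,x_0)$ in \eqref{per}.

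\smallskip
{\it Step 1: $q_1\neq0$.} Suppose that $q_1=0$, so that $K\ge0$. If $q_2\neq0$, then $H>0$ and hence $c=1$. This is impossible, because $\dot\tau=-q_2^2<0$. So $q=0$. If $H=0$, then $Z=\xi\sin\theta=0$. In this case $t$, $x$ and $y_2$ are constant, contrary to lemma \ref{L1}(c). Therefore $K>0$ and $c=1$.

By \eqref{wall}, the flow on $\{q=0\}$ is tangent to $\{x=w\}$ for every wall $w$. If $x$ is constantly a wall, then $\dot\xi=-a'K<0$, which contradicts $c=1$. So $x$ avoids the walls. It follows that $x_0=0$, that $\dot x$ has a zero, and that $x$ stays in the interior of $J$ or of $I$.

In the interior of $J$ we have $Z^2=2K>0$, so $\dot x=a\nu Z$ has no zero. In $I$ we have $\dot\xi=-a'K<0$ at every zero of $\xi$. Thus $\xi$ has no zero by lemma \ref{L2}, and neither has $\dot x=a\xi\sin^2\theta$. Both cases are contradictory.

\smallskip
{\it Step 2: confinement.} By step 1 the function $q_1$ has a constant sign. If $x_0>0$, then $x$ passes a lift of each wall with $\dot x\ge0$. If $x_0<0$, it does so with $\dot x\le0$. Since both signs occur in \eqref{wall}, we conclude that $x_0=0$. By lemma \ref{L2} the function $x$ meets no wall. Hence it stays in the interior of $J$, or in an interval of $I$ on which $\sin\theta\ne0$.

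Lemma \ref{L1}(a) gives $c=e^{-t_0}$, and also $c=e^{t_0}$ if $q_2\ne0$. Together with lemma \ref{L1}(b) this shows
\begin{equation}\label{null}
t_0\ne0\iff c\ne1,\qquad\text{and in this case }q_2=0\text{ and }K=0 .
\end{equation}

\smallskip
{\it Step 3: $x$ does not stay in the interior of $J$.} There we have $\theta=0$ and
$$\frac{\dot x}{\nu(x)}-\dot t=\frac{aq_1}{\nu}\ne0 .$$
Integration over $[0,T]$ gives $t_0\ne0$, because $x(T)=x(0)$. So \eqref{null} applies. At a zero of $\dot x=a(\nu Z+q_1)$ we have $Z=-q_1/\nu$, and $K=0$ gives $\xi=-q_1/(2\nu^2)$. At such a time
$$\dot Z=\dot\tau+\nu\dot\xi=a\xi q_1-a\nu\nu'\xi Z=a\xi q_1(1+\nu'),$$
and therefore
$$\ddot x=a(\nu\dot Z+\dot q_1)=\frac{a^2q_1^2}{2\nu}\,(1-\nu')>0 .$$
This is impossible at a maximum of $x$.

\smallskip
{\it Step 4: $x$ does not stay in $I$.} There we have $\nu=0$ and $Z=\tau$. The equation for $\xi$ has the form
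$$\dot\xi=-\tfrac12a'\tau^2+\kappa\,\xi$$
with a continuous function $\kappa$ on $[0,T]$. Thus $e^{-\int\kappa}\xi$ is nonincreasing. Since $\xi(T)=c\,\xi(0)$ with $c>0$, either $\xi$ has no zero, or $\xi$ and $\tau$ vanish identically.

In the second case the equation for $\tau$ gives $q_2=0$, and then $t$, $q_1$ and $y_1$ are constant. The function $x$ solves the autonomous equation $\dot x=q_1a(x)\cos\theta(x)$ and satisfies $x(T)=x(0)$, so it is constant too. This contradicts lemma \ref{L1}(c). Hence $\xi$ has a constant sign.

We claim that $\xi q_1\cos\theta<0$ at all times. Suppose this fails at a time when $x=w$. The signs of $\xi$ and $q_1$ are constant, so it fails whenever $x=w$. At all these times
$$\xi\dot x=a(\xi^2\sin^2\theta+\xi q_1\cos\theta)>0 .$$
This contradicts lemma \ref{L2} and proves the claim.

It follows that $\cos\theta$ has no zero along the geodesic, and that $\dot\tau<0$. As $\tau(T)=c\,\tau(0)$ with $c>0$, we have $c\ne1$, and $\tau$ has no zero. So \eqref{null} applies again. Let $\e=\pm1$ be the sign of $\tau\xi\sin\theta$, which is constant. At a zero of $\dot x$ we have $q_1\cos\theta=-\xi\sin^2\theta$, and $K=0$ gives $\tau=\e\,\xi\sin\theta$. At such a time
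$$\dot\xi=-a\theta'\xi^2\tan\theta,\qquad \dot q_1\cos\theta=\e a\,\xi^2\sin^3\theta,$$
and therefore
$$\ddot x=a(\dot\xi\sin^2\theta+\dot q_1\cos\theta)=a^2\xi^2\sin^3\theta\,\Big(\e-\frac{\theta'}{\cos\theta}\Big).$$
By \eqref{theta} the function $\sin^3\theta\,(\e-\theta'/\cos\theta)$ has no zero on the interval $x([0,T])$. So $\ddot x$ is nonzero and has the same sign at a maximum and at a minimum of $x$. This contradiction finishes the proof.
\end{proof}

\begin{remark}
Both families are incomplete. For \eqref{H5} take $H=0$, $P(W)>0$ and $q_i=0$ for $i\ge2$. Then $\dot P(W)=\frac12P(W)^2$, so $P(W)$ blows up in finite time.

For \eqref{H4} start at $x_*$ with $q_2=K=0$ and $\tau<0$. While $x\in I$ we have $\dot\tau\le-\frac12a\tau^2$. The conditions $K=0$ and $\tau\ne0$ exclude $\cos\theta=0$, so $x$ never leaves $I$. Hence $\tau$ blows up in finite time.
\end{remark}

\subsection{Bounded geodesics}

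Theorem \ref{Tb} shows that one cannot go further and make all geodesics incomplete. The proof adapts the classical intersection property of exact area preserving maps of the annulus.

\begin{proof}[Proof of theorem \ref{Tb}]
Let $n=\dim M$. After passing to a double cover if necessary, choose a vector field $X$ with $g(X,X)=-1$. Put $f(v)=g(v,X)$, and define a Riemannian norm by $|v|^2=g(v,v)+2f(v)^2$.

Let $G$ be the geodesic spray, and let $Y=G/|v|$ on the complement of the zero section. The field $Y$ is invariant under positive dilations. Since $M$ is compact, its flow $\psi_s$ is complete, and there is a constant $C$ with
\begin{equation}\label{lip}
\Big|\frac{d}{ds}\log|\psi_sv|\Big|\le C .
\end{equation}

Let $E$ be a component of $\{g(v,v)=1\}$, and put $\Sigma=E\cap\{f=0\}$. Then $\Sigma$ is a closed connected manifold on which $|v|=1$, and $E\cong\Sigma\times\R$ with second coordinate $f$. The Liouville form restricts to a contact form $\lambda$ on $E$ with Reeb field $G$. So the volume form $\Omega=|v|\,\lambda\wedge(d\lambda)^{n-1}$ satisfies $\iota_Y\Omega=(d\lambda)^{n-1}$. As $E$ is connected and noncompact, $\Omega=d\beta$ for some form $\beta$. Cartan's formula and Stokes' theorem give
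\begin{equation}\label{flux}
\frac{d}{ds}\int_\Sigma\psi_s^*\beta=\int_\Sigma\psi_s^*(d\lambda)^{n-1}=0 .
\end{equation}

We claim that $\psi_T(\Sigma)$ meets $\Sigma$ for every $T>0$. Both hypersurfaces are connected and separate the two ends of $E$. If they were disjoint, they would bound a compact domain with nonempty interior. By \eqref{flux} its volume would be zero. This proves the claim.

Choose $v_T\in\Sigma$ with $\psi_Tv_T\in\Sigma$. Let $R_T$ be the maximum of $|\psi_sv_T|$ on $[0,T]$, attained at $s_T$.

If $R_T$ stays bounded along a sequence $T\to\infty$, then the vectors $\psi_{T/2}v_T$ accumulate at a vector of $E$ with bounded orbit. Otherwise $R_T\to\infty$, and \eqref{lip} gives $s_T\to\infty$ and $T-s_T\to\infty$. The unit vectors $R_T^{-1}\psi_{s_T}v_T$ then accumulate at a lightlike vector $w$ with $|\psi_sw|\le1$ for all $s\in\R$. The fields $Y$ and $G$ have the same orbits, so in both cases we obtain a bounded geodesic.
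\end{proof}

The lightlike alternative is needed: in example \ref{Esol} the only bounded geodesics are the $y_1$-lines.

\subsection{Surfaces}

\begin{proof}[Proof of theorem \ref{T2}]
Consider the torus first. Let $L^\pm$ be the union of the closed leaves of $\mathfrak F^\pm$. By section \ref{S32}, each of these closed sets has at least $m$ components. All closed leaves represent a generator of $\ker\rho\cong\Z$.

The sets $L^+$ and $L^-$ are disjoint. Indeed, on a finite cover where both foliations are oriented, all intersections of a leaf of $\mathfrak F^+$ with a leaf of $\mathfrak F^-$ have the same sign, whereas two closed leaves have intersection number zero. Hence $L^+\cup L^-$ has at least $2m$ components. Its complement consists of at least $2m$ open annuli with lightlike boundary, which we call {\it gaps}.

Consider a gap and one of its boundary curves, say a leaf of $\mathfrak F^+$. A nearby leaf of $\mathfrak F^+$ in the gap is not closed. Follow it once around and close it up by a short arc of $\mathfrak F^-$. Near the boundary curve, orient the two foliations by these two arcs. The oriented directions span a field of causal cones of $g$ or of $-g$. For this metric our loop is causal and has a corner, so it can be deformed into a timelike loop \cite[Proposition 10.46]{ON}.

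By lemma \ref{Lann} the closure of the gap contains a definite closed geodesic. It cannot be tangent to the lightlike boundary, so it lies in the gap. This gives $2m$ definite closed geodesics.

Now let the torus be the orientation cover of a Klein bottle, with deck transformation $\sigma$. Geodesics in gaps from different $\sigma$-orbits have different projections. It therefore suffices to find $m+1$ orbits of gaps, and we may assume that the number $r\ge2m$ of gaps is finite.

The components of $L^+\cup L^-$ and the gaps are the vertices and edges of an $r$-gon. Since $\sigma$ reverses the orientation, it exchanges $L^+$ and $L^-$, and $\rho\circ\sigma_*=-\rho$. So $\sigma$ acts by $-1$ on $H_1(T^2,\Z)/\ker\rho$, and it induces a reflection of the $r$-gon without fixed vertices. Such a reflection fixes two edges. The number of orbits of gaps is therefore $r/2+1\ge m+1$.

The next example shows that both bounds are attained.
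\end{proof}

\begin{exmp}
We use a variant of the tori in \cite{Su}. Put $u=\cos(2\pi mx)$, $v=\sin(2\pi mx)$ and
$$g_m=u\,(dx^2-dy^2)+2v\,dx\,dy\qquad\text{on }\R^2/\Z^2 .$$
The spacelike eigendirection has angle $\pi mx$, so the winding number is $m$. Along a geodesic, $C=v\dot x-u\dot y$ and $E=g_m(\dot\gamma,\dot\gamma)$ are constant, and
$$\dot x^2=C^2+Eu,\qquad \ddot x=-\pi mEv .$$

Consider a closed geodesic. At the zeros of $u$ we have $\dot x=\pm C$ with alternating signs. If $C\ne0$, the geodesic avoids these zeros, as in step 2 above. If $C=0$ and it meets one, then it runs along the lightlike circle through that point. There $\ddot y=\pi m\dot y^2\ne0$, so it is not closed.

Thus a closed geodesic stays between two consecutive zeros of $u$. Let $\bar x$ be their midpoint. At a zero of $\dot x$ we have $Eu=-u^2\dot y^2<0$, so $\ddot x$ has the sign of $x-\bar x$. Hence $\max x\le\bar x\le\min x$. It follows that the closed geodesics are exactly the $2m$ circles $x=j/(2m)$.

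The isometry $(x,y)\mapsto(-x,y+\frac12)$ preserves two of these circles and exchanges the others in pairs. The quotient is a Klein bottle with exactly $m+1$ closed geodesics.
\end{exmp}

\begin{remark}
For odd $m$, the smallest orientable and time orientable cover of this Klein bottle has four sheets, and its cones make $m$ full turns. Corollary 4.15 in the arXiv version of \cite{Su} would give $2m$ closed geodesics here. For odd $m\ge3$ that bound has to be replaced by the one in theorem \ref{T2}.
\end{remark}

\end{document}
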